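\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\im}{\mathrm i}
\newcommand{\bL}{\mathbf L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\mT}{\mathbf m\cdot\mathbf T}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\begin{document}
\title{Asymptotic stability of ground states of the pure power NLS on the line for $16/11\le p\le 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the ground states of the pure power Nonlinear Schr\"odinger equation on the line are asymptotically stable in $H^1$ for all but finitely many $p\in[16/11,2]$, with no symmetry assumption and no numerical input. Cuccagna and Maeda treated $p$ close to $2$, where there is one internal mode. In our range there are up to three, and the last one may decay so slowly in space that the integral in the Fermi Golden Rule diverges. We show that such a mode is damped by the harmonics generated where its tail overtakes the tail of the soliton.
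\end{abstract}

\section{Introduction}

The subject of this paper is the focusing Nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\im\partial_tu+\partial_x^2u=-f(u),\qquad f(u)=|u|^{p-1}u,\qquad x\in\R,\quad 1<p\le2 .
\end{equation}
Throughout, $\beta=(p-1)/2$. The ground states are
\[
\phi_\omega(x)=\omega^{\frac1{p-1}}\phi(\sqrt\omega x),\qquad \phi(x)=(1+\beta)^{\frac1{2\beta}}\sech^{\frac1\beta}(\beta x).
\]
They give solutions $e^{\im\omega t}\phi_\omega$, which can be rotated, translated and boosted. We recall a result of Cazenave and Lions \cite{CL}.

\begin{theorem}[Orbital Stability]\label{orb}
Given $\omega_0,\epsilon>0$, every solution with $u(0)$ close enough to $\phi_{\omega_0}$ in $H^1$ satisfies $\inf_{\vartheta,D}\|u(t)-e^{\im\vartheta}\phi_{\omega_0}(\cdot-D)\|_{H^1}<\epsilon$ for all $t\in\R$.
\end{theorem}

For $u=e^{\im t}(\phi+r)$, the linearized equation is $\im\partial_t(r,\bar r)^\intercal=H(r,\bar r)^\intercal$, where
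\[
H=\sigma_3(-\partial_x^2+1-V),\quad V=\phi^{p-1}(1+\beta K),\quad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad K=\begin{pmatrix}1&1\\1&1\end{pmatrix}.
\]
The internal modes are the eigenvalues $\lambda_1\le\dots\le\lambda_J$ of $H$ in $(0,1)$, with real eigenfunctions $\xi_j=(\xi_{j1},\xi_{j2})^\intercal$. Put
\[
\kappa_j=\sqrt{1-\lambda_j},\qquad d_j=2\kappa_j+p-2 .
\]
The function $\xi_j$ decays at the rate $\kappa_j$, so the quadratic term $\phi^{p-2}\xi_{j1}^2$ of the nonlinearity has size $e^{-d_j|x|}$. We call the mode \emph{strongly bound} if $d_j>0$ and \emph{weakly bound} if $d_j<0$. The next statement refines bounds of Chang et al.\ \cite{Chang}.

\begin{proposition}[Internal Modes]\label{modes}
Let $1<p\le2$.
\begin{enumerate}
\item The $\lambda_j$ are simple, and $1-(j+\frac12)\beta<\kappa_j\le1-j\beta$.
\item $\lambda_1$ always exists. For $j\ge2$, $\lambda_j$ exists exactly for $p$ in an interval $(1,p_j)$, and $\lambda_j\to1$ as $p\uparrow p_j$. We have $p_2\le\frac{13}7$ and $\frac{13}9\le p_4\le\frac{16}{11}$.
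\item We have $d_1>0$. We have $d_2>0$ if $p\le5/3$, and in particular if $J\ge3$.
\item If $p\ge13/9$, then $\lambda_1>1/2$, and $d_3<0$ whenever $\lambda_3$ exists.
\end{enumerate}
\end{proposition}

The following is due to Cuccagna and Maeda \cite{CM243}; see also Remark \ref{acc}.

\begin{proposition}[No Threshold Resonance]\label{nores}
Let $\widetilde{\mathbf F}$ be the set of $p>1$ for which $HY=Y$ has no bounded solution $Y\neq0$. The complement of $\widetilde{\mathbf F}$ is discrete in $(1,\infty)$.
\end{proposition}

To a strongly bound mode we attach in \eqref{Gamma} the usual constant $\Gamma_j$ of the nonlinear Fermi Golden Rule (FGR).

\begin{proposition}\label{generic}
Let $\mathbf F$ be the set of $p\in[p_4,2]$ for which each internal mode is either weakly bound, or strongly bound with $\Gamma_j\ne0$. Then $[p_4,2]\setminus\mathbf F$ is finite.
\end{proposition}

In Section \ref{sec:mod} we construct a profile
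\begin{equation}\label{profile}
\phi[z]=\phi+\sum_{j=1}^J(z_j\xi_{j1}+\bar z_j\xi_{j2})+W[z_J],\qquad z\in\C^J .
\end{equation}
Here $\|W[z_J]\|_{H^1}=o(|z_J|)$, and $W=0$ unless the mode $J$ is weakly bound. Our main result reads as follows.

\begin{theorem}\label{main}
Let $p\in\widetilde{\mathbf F}\cap\mathbf F$. This holds for all but finitely many $p$ in $[p_4,2]\supset[16/11,2]$. For all $\omega_0,a_0,\epsilon>0$ there is $\delta_0>0$ with the following property. If $\|u(0)-\phi_{\omega_0}\|_{H^1}<\delta_0$, then there are $\vartheta,\omega,v,D\in C^1(\R,\R)$, $z\in C^1(\R,\C^J)$, $\omega_+>0$ and $v_+\in\R$ such that the solution of \eqref{nls} satisfies
\begin{gather}
u(t,x)=e^{\im\vartheta+\frac\im2v(x-D)}\,\omega^{\frac1{p-1}}\big(\phi[z(t)]+\eta(t)\big)\big(\sqrt\omega(x-D)\big),\label{dec}\\
\int_\R\Big(\|e^{-a_0\langle x\rangle}\eta(t)\|_{H^1}^2+|z(t)|^4\Big)dt<\epsilon,\qquad \langle x\rangle=\sqrt{1+x^2},\label{int}\\
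\lim_{t\to+\infty}\|e^{-a_0\langle x\rangle}\eta(t)\|_{L^2}=0,\qquad\lim_{t\to+\infty}z(t)=0,\label{lim1}\\
\lim_{t\to+\infty}\omega(t)=\omega_+,\qquad\lim_{t\to+\infty}v(t)=v_+ .\label{lim2}
\end{gather}
If the mode $J$ is weakly bound, then $q=p/(1-\kappa_J)<2$ and
\begin{equation}\label{fast}
\int_\R|z_J(t)|^{2q}\,\big|\log|z_J(t)|\big|^{-4p-8}\,dt<\infty .
\end{equation}
\end{theorem}

\begin{remark}
As $\eta$ stays bounded in $H^1$, it follows that $e^{-\im\vartheta(t)}u(t,\cdot+D(t))\to e^{\im v_+x/2}\phi_{\omega_+}$ locally uniformly.
\end{remark}

\begin{remark}
The statement one would like is asymptotic stability for every $p\in(1,5)\setminus\{3\}$. We fall short of it even for $p\le2$: we do not locate the finite exceptional set, and we do not treat $p<p_4$. The endpoint $p_4$ is where a second weakly bound mode appears. Heuristically, two such modes generate all the frequencies $n_1\lambda_3+n_2\lambda_4$ at the same order. These in general accumulate at the threshold, and our construction of $W$ breaks down.
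\end{remark}

To our knowledge, the only earlier result of this kind for \eqref{nls} with $p\le2$ is by Cuccagna and Maeda \cite{CM}. They prove \eqref{dec}--\eqref{lim2} for $0\le 2-p\ll1$ outside a discrete set, taking numerical results of \cite{Chang} as hypotheses. In their range there is a single mode and it is strongly bound. For exponents $p>2$ see \cite{CM24D1,CM243}, and for a Klein--Gordon analogue with $5/3<p\le2$ see \cite{CMMS}. Perturbations of the cubic NLS are treated by Martel \cite{M1,M2} and Rialland \cite{R}. Damping of internal modes through the FGR goes back to Sigal \cite{Sigal}.

The architecture of our proof is that of \cite{CM24D1,CM}. It consists of a refined profile, the first virial inequality of Kowalczyk, Martel and Mu\~noz \cite{KMM} in the Galilean form of \cite{M1}, a Kato smoothing estimate, and an FGR functional in the style of Kowalczyk and Martel \cite{KM}. There are two new ingredients.

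The first concerns a weakly bound mode. Its tail equals that of the soliton at a distance $X\sim\log(1/|z_J|)$, where both have size $\sigma=|z_J|^{1/(1-\kappa_J)}$. There $f$ cannot be Taylor expanded, and it produces all the harmonics $n\lambda_J$ at the order $\sigma^p\gg|z_J|^2$. The corrector $W$ replaces this distant source by one near the origin that emits the same radiation. The waves coming from $X$ and $-X$ can interfere destructively, but we prove that they do not for some $n\sim X^2$. So this mode needs no FGR hypothesis.

The second is the proof of Proposition \ref{generic}. In \cite{CM} the constant $\Gamma_1$ is continued analytically to $p$ near $3$, where the second mode does not exist. We continue $\Gamma_j$ in the opposite direction, past $2\lambda_j=1$, and study the singular limit $p\to1$.

\section{Linearization}\label{sec:lin}

We use the following known facts; see \cite{W}, \cite[\S2]{Chang} and \cite[\S\S2, 8]{CM}. The spectrum of $H$ is real and symmetric, with essential part $\R\setminus(-1,1)$. The eigenvalues $\pm\lambda_j$ are semisimple. The generalized kernel has dimension four and is spanned by the vectors $(r,\bar r)^\intercal$, where $r$ is a component of $\im\mathbf T\phi$ and
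\[
\mathbf T=\Big(1,\ x,\ \im\partial_x,\ \im\big(\tfrac1{p-1}+\tfrac x2\partial_x\big)\Big).
\]

\begin{notation}
\begin{enumerate}
\item For $b\in\R$, the spaces $L^2_b$ and $H^k_b$ have norms $\|e^{b\langle x\rangle}\cdot\|_{L^2}$ and $\|e^{b\langle x\rangle}\cdot\|_{H^k}$. For $\C^2$-valued functions, $(Y,Z)=\int Y^\intercal Z$ is bilinear. For scalar functions, $\langle r,r'\rangle=\Re\int r\overline{r'}$. The standard basis of $\C^2$ is $e_1,e_2$.
\item $\chi$ is smooth and even, with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$, and $\chi_A=\chi(\cdot/A)$.
\item Let $\bL_E=\sigma_3(H-E)$, which is real and symmetric, and let $Lr=-r''+r-Df(\phi)r$. For $Y\in\C^2$ put $[Y]=Y_1+\overline{Y_2}$. Then $L[Y]=[\bL_0Y]$ and $\im[Y]=[\im\sigma_3Y]$, so
\begin{equation}\label{bracket}
(L-\im\partial_t)[e^{-\im Et}Y]=[e^{-\im Et}\bL_EY].
\end{equation}
\item $1-P$ is the spectral projection of $H$ on its eigenvalues in $(-1,1)$, and $\Pi=\sigma_3P\sigma_3$ is the transpose of $P$. On scalar functions we define $P[Y]=[PY]$ and $\Pi[Y]=[\Pi Y]$. Then $\bL_EP=\Pi\bL_E$, $LP=\Pi L$ and $\im P=\Pi\im$.
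\item Let $N(r)=f(\phi+r)-f(\phi)-Df(\phi)r$. Its quadratic part is
\[
Q(r)=\beta\phi^{p-2}\mathsf q(r,\bar r),\qquad \mathsf q(u,w)=\tfrac{1+\beta}2u^2+(1+\beta)uw-\tfrac{1-\beta}2w^2 .
\]
By homogeneity, for $0\le\varepsilon\le1$,
\begin{align}
|Df(u)-Df(u')|&\lesssim|u-u'|(|u|+|u'|)^{p-2}\le|u-u'|^{p-1},\label{f1}\\
|N(r)|+|r||DN(r)|&\lesssim|r|^2(\phi+|r|)^{p-2},\label{f2}\\
|N(r+r')-N(r)-N(r')|&\lesssim|r||r'|(\phi+|r|+|r'|)^{p-2},\label{f3}\\
|N(r)-Q(r)|&\lesssim\phi^{p-2-\varepsilon}|r|^{2+\varepsilon}.\label{f4}
\end{align}
For \eqref{f3}, assume $|r'|\le|r|$ and apply \eqref{f1} to $\int_0^1(Df(\phi+r+sr')-Df(\phi+sr'))r'ds$.
\end{enumerate}
\end{notation}

\begin{proof}[Proof of Proposition \ref{modes}]
Let $\mathsf s=\sech^2(\beta x)$, $S=\partial_x+\tanh(\beta x)$ and
\begin{align*}
L_+&=-\partial_x^2+1-p\phi^{p-1},& L_-&=-\partial_x^2+1-\phi^{p-1},\\
L_2&=-\partial_x^2+1-(1-\beta)\mathsf s,& L_3&=-\partial_x^2+1-(1-\beta)(1-2\beta)\mathsf s .
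\end{align*}
By \cite[\S3]{Chang}, or by direct computation, $L_-=S^*S$, $L_2=SS^*$ and $SL_+S^*=S^*L_3S$. Hence $S^2L_+L_-=L_2L_3S^2$. Let $0<E<1$. The equation $HY=EY$ is equivalent to $L_+u=Ew$, $L_-w=Eu$, with $u,w=Y_1\pm Y_2$. The kernel of $S^2$ is spanned by $\phi$ and $x\phi$, which $L_+L_-$ annihilates, and $S^*$ is injective on $L^2$. So the identity and its adjoint show that $\ker(H-E)$ has the same dimension as the kernel of the form
\[
\mathfrak q_E(u,w)=\langle L_2u,u\rangle+\langle L_3w,w\rangle-2E\langle u,w\rangle .
\]
We have
\begin{equation}\label{bottom}
L_2\ge1-(1-\beta)^2,\qquad L_3\ge1-(1-2\beta)^2 .
\end{equation}
Thus $\mathfrak q_0$ is positive definite, and by the min--max principle the Morse index of $\mathfrak q_E$ is $n(E)=\#\{j:\lambda_j<E\}$. The Morse index of $-\partial_x^2+1-E-\mu\mathsf s$, $\mu\ge0$, is known explicitly:
\[
n(E,\mu)=\#\big\{j\ge1:\ \sqrt{1-E}<\sqrt{\mu+\beta^2/4}-(j-\tfrac12)\beta\big\}.
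\]
Restricting to $u=w$ gives $n(E)\ge n(E,(1-\beta)^2)$, and $L_3\ge L_2$ gives $n(E)\le n(E,1-\beta)$. These are the bounds in 1. The intervals in 1 are disjoint, so the eigenvalues are simple. We also get $d_j>1-(2j-1)\beta$, which proves 3, and the existence of $\lambda_j$ for $\beta\le2/(2j+1)$.

For a sharper bound, write $-2E\langle u,w\rangle=E\|u-w\|^2-E\|u\|^2-E\|w\|^2$ and use $\|u-w\|^2\ge\int\mathsf s|u-w|^2$. Then $\mathfrak q_E\ge-\partial_x^2+1-E-\mathsf s\mathbf M$, for a constant symmetric matrix $\mathbf M$ with eigenvalues $(1-\beta)^2-E\pm\sqrt{E^2+\beta^2(1-\beta)^2}$. For $E\ge1/2$ the smaller one is negative, so
\begin{equation}\label{sharp}
n(E)\le n\Big(E,(1-\beta)^2\big(1+\tfrac{\beta^2}{2E}\big)\Big).
\end{equation}
Letting $E\uparrow1$, we see that $\lambda_j$ does not exist if $(1-\beta)^2(1+\beta^2/2)<j(j-1)\beta^2$. This holds for $(j,\beta)=(2,\frac37)$ and $(4,\frac5{22})$. The form $\mathfrak q_E$ is continuous and increasing in $\beta\in(0,\frac12]$, so 2 follows.

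Finally let $\beta\ge2/9$. By \eqref{bottom}, $\lambda_1^2\ge\frac{32}{81}\cdot\frac{56}{81}>\frac14$. Then \eqref{sharp} gives
\[
\kappa_3\le\sqrt{(1-\beta)^2(1+\beta^2)+\beta^2/4}-\tfrac52\beta<1-\tfrac72\beta+\beta^2<\tfrac12-\beta,
\]
which means $d_3<0$.
\end{proof}

The injectivity in the next lemma is an argument of Perelman \cite{P} and of Krieger and Schlag \cite{KS}.

\begin{lemma}\label{fred}
Let $E>0$ and $\Re\sqrt{1-E}<b<1$. On even functions, and on odd functions, $\bL_E:H^2_b\to L^2_b$ is injective with closed range of codimension one.
\end{lemma}

\begin{proof}
Let $k^2=E-1$. For $V=0$ the second component is invertible. The first is solved for $x\ge 0$ by
\begin{equation}\label{volt}
Y_1(x)=-\int_x^\infty\frac{\sin k(x'-x)}kF_1(x')\,dx',
\end{equation}
subject to one condition, $Y_1'(0)=0$ or $Y_1(0)=0$. Since $V$ is a compact perturbation, the index is $-1$.

Let $\bL_EY=0$ with $0\ne Y\in H^2_b$. In the variable $\zeta=\tanh(\beta x)$,
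\[
\beta^2\big((1-\zeta^2)Y'\big)'-\frac{1-E\sigma_3}{1-\zeta^2}Y+(1+\beta)(1+\beta K)Y=0 .
\]
The singular points $\pm1,\infty$ are regular. The exponents at $\pm1$ are $\pm\sqrt{1-E}/2\beta$ and $\pm\sqrt{1+E}/2\beta$. The decay of $Y$ allows only the largest, whose Frobenius series starts with $e_2$. So $Y=(1-\zeta^2)^{\sqrt{1+E}/2\beta}\mathcal P(\zeta)$, with $\mathcal P(1)$ parallel to $e_2$ and $\mathcal P$ entire of polynomial growth. Thus $\mathcal P$ is a polynomial. Put $s=\sqrt{1+E}+\beta\deg\mathcal P$. Letting $\zeta\to\infty$, the top coefficient of $\mathcal P$ is an eigenvector of $(1+\beta)(1+\beta K)$ with eigenvalue $s(s+\beta)$. Hence $s\in\{1,1+\beta\}$ and $\deg\mathcal P=0$. But $e_2$ is not an eigenvector of $K$.
\end{proof}

\begin{lemma}\label{tail}
Each $\xi_j$ is even or odd, and it is $O(\phi^{\kappa_j})$ together with its derivatives. For $j\ge2$ it can be normalized so that $\xi_j=\phi^{\kappa_j}(e_1+O(\phi^{2\beta}))$ for $x\ge0$.
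\end{lemma}

\begin{proof}
Parity follows from simplicity, and the decay from standard ODE asymptotics. Insert $V\xi_j=O(e^{-(\kappa_j+2\beta)|x|})$ in
\begin{equation}\label{LS}
\xi_j=(-\partial_x^2+1-\lambda_j\sigma_3)^{-1}V\xi_j .
\end{equation}
For $j\ge2$ we have $\kappa_j+2\beta\le1$, so $\xi_j=Ce^{-\kappa_jx}e_1+O(e^{-(\kappa_j+2\beta)x})$ for $x\ge0$. Lemma \ref{fred} gives $C\ne0$. Finally, $\phi=c_0e^{-x}(1+O(e^{-2\beta x}))$ for a constant $c_0>0$.
\end{proof}

Until the end of Section \ref{sec:low} we fix $p\in\widetilde{\mathbf F}\cap\mathbf F$ and set
\[
c_1=\min\{\beta,\kappa_J,|d_1|,\dots,|d_J|\},\qquad a=c_1/100,\qquad b=9a .
\]
Implicit constants, and the small exponents denoted by $c>0$, depend only on $p$. Let $\psi_k=(1-\chi)e^{\im k|x|}e_1$ in the even case, and multiply it by $\operatorname{sgn}x$ in the odd case. As in \cite{CDM}, we obtain resolvent bounds from Fredholm theory rather than from Jost functions.

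\begin{lemma}\label{res}
Let $F\in L^2_b$. The following bounds are uniform in $E$.
\begin{enumerate}
\item For every $E\in\R$ there is $Z$, linear in $F$, with $\bL_EZ=\Pi F$ and $\|Z\|_{L^\infty}\lesssim\|F\|_{L^2_a}$. For $E\in\{0,\lambda_J\}$ we also have $\|Z\|_{H^1_b}\lesssim\|F\|_{L^2_b}$.
\item Let $E=1+k^2\ge2\lambda_1$, $k>0$, and fix a parity. There are $g,h$ of this parity with
\[
\bL_Eg=0,\qquad(h,g)=1,\qquad\|g\|_{L^\infty}+\|h\|_{L^2_b}\lesssim1,
\]
such that each $F$ of this parity can be written, with $Y$ linear in $F$, as
\[
F=\bL_EY+(F,g)h,\qquad k\|Y\|_{L^2_b}+\|Y\|_{H^1_b}\lesssim\|F\|_{L^2_b}.
\]
Moreover $(\Pi F,g)=(F,g)$. In the even case
\begin{equation}\label{g}
g=\cos(kx)e_1+\alpha\psi_k+\tilde g,\qquad k|\alpha|+k\|\tilde g\|_{L^2_b}+\|\tilde g\|_{H^1_b}\lesssim1,
\end{equation}
and in the odd case the same holds with $\sin(kx)$.
\end{enumerate}
\end{lemma}

\begin{proof}
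In each parity consider $T_k(Y,\alpha)=\bL_{1+k^2}(Y+\alpha\psi_k)$, from $H^2_b\times\C$ to $L^2_b$. It has index zero by Lemma \ref{fred}. Let $k>0$ and suppose that $Z=Y+\alpha\psi_k$ solves $\bL_{1+k^2}Z=0$. Then $\Im(\overline Z^\intercal Z')$ is constant, is odd, and tends to $k|\alpha|^2$ at $+\infty$. So $\alpha=0$, and $Y=0$ by Lemma \ref{fred}. The operator $T_0$ is injective because $p\in\widetilde{\mathbf F}$. Thus $T_k$ is invertible for $k\ge0$ and, by continuity, for small imaginary $k$. We claim that for these $k$
\begin{equation}\label{Tk}
(1+|k|)(|\alpha|+\|Y\|_{L^2_b})+\|Y\|_{H^1_b}\lesssim\|T_k(Y,\alpha)\|_{L^2_b}.
\end{equation}
Only large $k$ need an argument. For $V=0$ the bound follows from the kernel $\frac\im{2k}e^{\im k|x-x'|}$, from its decaying analogue in the second component, and from \eqref{volt} for $x\ge2$. Then $\|V(Y+\alpha\psi_k)\|_{L^2_b}$ gains a factor $1/k$, and a Neumann series proves \eqref{Tk}. The same holds with $a$ in place of $b$.

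This gives 1 for $E\ge E_0$, with some $E_0\in(\lambda_J,1)$. For $0\le E\le E_0$ take $Z=(H-E)^{-1}P\sigma_3F$, which is uniformly bounded in $H^2$. The weighted bound follows from $Z=(-\partial_x^2+1-E\sigma_3)^{-1}(VZ+\Pi F)$. For $E<0$, exchange the two components.

For 2, define $g$ by \eqref{g} with $(\tilde g,\alpha)=T_k^{-1}(V\cos(kx)e_1)$, and likewise in the odd case. Integration by parts gives $(\bL_E\psi_k,g)=-2\im k$ in the even case and $2k$ in the odd case. Set $h=\bL_E\psi_k/(\bL_E\psi_k,g)$. Writing $F$ as an image under $T_k$ and pairing with $g$ gives the decomposition. Finally $\operatorname{Ran}(1-\Pi)=\bL_E\operatorname{Ran}(1-P)$, and $g$ annihilates this space.
\end{proof}

\begin{remark}\label{acc}
We have $p\in\widetilde{\mathbf F}$ exactly when $T_0$ is invertible in both parities. Since $T_0$ is an analytic Fredholm family in $p$, the discrete set of Proposition \ref{nores} has no accumulation point in $(1,\infty)$.
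\end{remark}

For a strongly bound mode, with $g^{(j)}$ the even function \eqref{g} at $E=2\lambda_j$, we define
\begin{equation}\label{Gamma}
Q_j=\beta\phi^{p-2}\begin{pmatrix}\mathsf q(\xi_{j1},\xi_{j2})\\ \mathsf q(\xi_{j2},\xi_{j1})\end{pmatrix}=O(\phi^{d_j}),\qquad\Gamma_j=(Q_j,g^{(j)}).
\end{equation}
This definition requires only $2\lambda_j>1$ and $d_j>0$. The terms of $Q([z_j\xi_j])$ in $z_j^2$ and $\bar z_j^2$ add up to $[z_j^2Q_j]$.

\section{Refined profile, modulation and proof of Theorem \ref{main}}\label{sec:mod}

Let $\mathcal S$ be the set of strongly bound modes, and put
\[
z'=(z_j)_{j\in\mathcal S},\qquad r_1=\sum_{j\in\mathcal S}[z_j\xi_j].
\]
By Proposition \ref{modes}, $\mathcal S\subset\{1,2\}$. Only the mode $J$ can be weakly bound, and then $J\ge2$. If no mode is weakly bound, the quantities $r_2,\sigma,\gamma_n,W,R_2$ below are set equal to zero.

Suppose that the mode $J$ is weakly bound. Write $\lambda=\lambda_J$, $\kappa=\kappa_J$ and, for small $\rho$,
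\[
z_J=\rho e^{\im\theta},\qquad r_2=[z_J\xi_J],\qquad\sigma=\rho^{\frac1{1-\kappa}},\qquad X=\log(c_0/\sigma).
\]
We have $|r_2|\lesssim B:=\rho\phi^\kappa$ and $B/\phi=(\sigma/\phi)^{1-\kappa}$. Hence $B^2(\phi+B)^{p-2}$ is comparable to $\sigma^p(\sigma/\phi)^{|d_J|}$ where $\phi\ge\sigma$, and to $\sigma^p(\phi/\sigma)^{p\kappa}$ where $\phi\le\sigma$. So
\begin{equation}\label{bump}
B^2(\phi+B)^{p-2}\lesssim\sigma^pe^{-c_1||x|-X|}.
\end{equation}
Expand in a Fourier series:
\[
N(r_2)=\sum_{n\in\mathbb Z}N_n(\rho,x)e^{\im n\theta}=\sum_{n\ge0}[e^{\im n\theta}F_n].
\]
Here the $N_n$ are real, $F_0=\frac12(N_0,N_0)^\intercal$, and $F_n=(N_n,N_{-n})^\intercal$ for $n\ge1$. Each $F_n$ has a parity in $x$, and it is even when $n$ is even. By Lemma \ref{res} with $E=n\lambda$ we can write
\begin{align*}
\Pi F_n&=\bL_{n\lambda}Y_n&&\text{for }n=0,1,\\
F_n&=\bL_{n\lambda}Y_n+\gamma_nh_n,\quad\gamma_n(\rho)=(F_n,g_n)&&\text{for }n\ge2 .
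\end{align*}
We define
\[
W=P\sum_{n\ge0}[e^{\im n\theta}Y_n],\qquad R_2=\sum_{n\ge2}[\gamma_ne^{\im n\theta}h_n].
\]

\begin{proposition}\label{prof}
We have
\begin{equation}\label{Fn}
\sum_{n\ge0}\langle n\rangle^{1/2}\Big(\langle n\rangle\|F_n\|_{L^2_b}+\rho\|\partial_\rho F_n\|_{L^2_b}\Big)^2\lesssim\sigma^{2p-2b}.
\end{equation}
The map $z_J\mapsto W$ is continuous into $H^1_b$ and $C^1$ into $L^2_b$, and
\begin{gather}
\|W\|_{H^1_b}+\rho\|DW\|_{L^2_b}\lesssim\sigma^{p-b}\le\rho\,\sigma^{p-1},\label{West}\\
(L+\im\lambda\partial_\theta)W=\Pi\big(N(r_2)-R_2\big).\label{Weq}
\end{gather}
\end{proposition}

\begin{proof}
Use the first bound in \eqref{f1} where $B\ll\phi$, and the second elsewhere. This gives
\[
|DN(r_2(\theta))-DN(r_2(\theta'))|\lesssim|\theta-\theta'|^{p-1}B(\phi+B)^{p-2}.
\]
Together with \eqref{f2}, it shows that for each $x$ the functions $N(r_2)$, $\partial_\theta N(r_2)$ and $\rho\partial_\rho N(r_2)$ have $C^{p-1}_\theta$ norms bounded by \eqref{bump}. As $p-1>1/4$, the same is true of their $H^{1/4}_\theta$ norms. The $L^2_b$ norm of \eqref{bump} is $O(\sigma^{p-b})$, so Parseval's identity gives \eqref{Fn}. By Cauchy--Schwarz,
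\begin{equation}\label{Fn1}
\sum_{n\ge0}\langle n\rangle^{-1/2}\Big(\langle n\rangle\|F_n\|_{L^2_b}+\rho\|\partial_\rho F_n\|_{L^2_b}\Big)\lesssim\sigma^{p-b},
\end{equation}
with uniform convergence. The linear maps $F_n\mapsto Y_n$ have norm $O(1)$ into $H^1_b$ and $O(\langle n\rangle^{-1/2})$ into $L^2_b$. This proves the regularity and \eqref{West}, with $DW[0]=0$. Equation \eqref{Weq} holds term by term by \eqref{bracket}.
\end{proof}

The next lemma takes the place of the FGR condition for the weakly bound mode.

\begin{lemma}\label{lower}
For each small $\rho>0$ there is $n\ge2$ with $|\gamma_n(\rho)|\gtrsim\sigma^pX^{-2p-4}$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to two exponentials.} Let $n\ge4$ be even and $k=k_n=\sqrt{n\lambda-1}$. Let $f_n(t)$ be the $n$-th Fourier coefficient of $\theta\mapsto f(1+te^{\im\theta})$, and set $M_n(s)=e^{-ps}f_n(e^{(1-\kappa)s})$. As in \eqref{bump}, $|M_n(s)|\lesssim e^{-c_1|s|}$ uniformly in $n$. For $x\ge0$, Lemma \ref{tail} gives
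\[
\phi=\sigma e^{-(x-X)}\big(1+O(e^{-2\beta x})\big),\qquad r_2/\phi=e^{(1-\kappa)(x-X)}\big(e^{\im\theta}+O(e^{-2\beta x})\big).
\]
By homogeneity, \eqref{f2} and \eqref{bump},
\[
N_n=\sigma^pM_n(x-X)+O\big(\sigma^pe^{-2\beta x}e^{-c_1|x-X|}\big).
\]
By \eqref{g}, $g_n=(\cos kx+\alpha_ne^{\im kx})e_1+O(e^{-bx})$ for $x\ge0$, with $\alpha_n=O(1/k)$. Hence, uniformly in $n$,
\begin{equation}\label{gam}
\gamma_n=2\sigma^p\Big(\Re\big(e^{\im kX}\widehat M_n\big)+\alpha_ne^{\im kX}\widehat M_n\Big)+O(\sigma^{p+b}),
\end{equation}
where
\[
\widehat M_n=\int_\R M_n(s)e^{\im ks}ds=\frac1{1-\kappa}I_n\Big(\frac{p-\im k}{1-\kappa}\Big),\qquad I_n(\nu)=\int_0^\infty f_n(t)t^{-\nu-1}dt .
\]
We have $f_n(t)=O(t^n)$ at $0$ and $f_n(t)=t^pf_{1-n}(1/t)=O(t^{p+1-n})$ at infinity. So $I_n$ is holomorphic in $0<\Re\nu<2$, a strip which contains our value of $\nu$.

\emph{Step 2: computation of $I_n$.} Let $\mathrm J_n$ denote the Bessel functions. By scaling,
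\[
f(w)=C_p\int_0^\infty\Big(\frac{sw}2-\mathrm J_1(s|w|)\frac w{|w|}\Big)\frac{ds}{s^{p+1}},
\]
with $0<C_p<\infty$ because $1<p<3$ and $\mathrm J_1(s)<s/2$. We use Graf's addition formula and Weber's integral \cite[\S\S11.3, 13.24]{Wa}:
\begin{gather*}
\mathrm J_1(s|w|)\frac w{|w|}=\sum_{l\in\mathbb Z}\mathrm J_{1-l}(s)\mathrm J_l(st)e^{\im l\theta}\quad\text{for }w=1+te^{\im\theta},\\
\int_0^\infty\mathrm J_l(s)s^{\mu-1}ds=2^{\mu-1}\frac{\Gamma(\frac{l+\mu}2)}{\Gamma(\frac{l-\mu}2+1)}\quad\text{for }l\ge0,\ -l<\Re\mu<\tfrac12 .
\end{gather*}
Since $n$ is even, $f_n(t)=C_p\int_0^\infty\mathrm J_{n-1}(s)\mathrm J_n(st)s^{-p-1}ds$. For $0<\Re\nu<1$, Fubini's theorem gives
\[
I_n(\nu)=\frac{C_p}{2^{p+2}}\,\frac{\Gamma(\frac{n+\nu}2-\frac{p+1}2)}{\Gamma(\frac{n+\nu}2+1)}\,\frac{\Gamma(\frac{n-\nu}2)}{\Gamma(\frac{n-\nu}2+\frac{p+1}2)} .
\]
The formula extends analytically to $0<\Re\nu<2$. In our case $|\nu|=O(\sqrt n)$, so Stirling's formula yields
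\begin{equation}\label{stir}
\widehat M_n=\frac{C_p}{1-\kappa}\,n^{-p-2}(1+o(1))\qquad\text{as }n\to\infty .
\end{equation}

\emph{Step 3: choice of $n$.} If $k_n\ge X$, then $(k_{n+2}-k_n)X\le1$. So for large $X$ there is an even $n$ with $X\le k_n\le2X$ and $\operatorname{dist}(k_nX,\pi\mathbb Z)\le1/2$. For this $n\sim X^2$, the claim follows from \eqref{gam} and \eqref{stir}.
\end{proof}

In all cases we now set
\[
R[z]=Q(r_1)+R_2,\qquad\cD(z)=\Big(|z'|^4+\sum_{n\ge2}|\gamma_n|^2\Big)^{1/2}.
\]
Lemma \ref{lower}, \eqref{Fn} and $\rho^2=\sigma^{p+|d_J|}$ give, for small $z$,
\begin{equation}\label{D}
|z|^2+\sigma^{p+a}\lesssim\cD\lesssim|z|,\qquad\sigma^{p-b}\lesssim\cD^{1-10a}.
\end{equation}

We turn to modulation. By scaling we take $\omega_0=1$. We choose first a large constant $A$, and then $\delta>0$ small in terms of $A$. Constants that may depend on $A$ are written $C_A$. By Theorem \ref{orb} and the implicit function theorem \cite{W}, if $\delta_0$ is small there are $C^1$ functions $\vartheta,\omega,v,D$ such that
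\begin{equation}\label{frame}
u(t,x)=e^{\im\vartheta+\frac\im2v(x-D)}\omega^{\frac1{p-1}}(\phi+r)(\tau,y),\qquad y=\sqrt\omega(x-D),\quad\frac{d\tau}{dt}=\omega,
\end{equation}
where $r$ has no component in the generalized kernel, and $|\omega-1|+|v|+\|r\|_{H^1}\le\delta$ for all times. We define $z$ and $\eta$ by
\[
(1-P)r=r_1+r_2,\qquad\eta=Pr-W[z_J].
\]
Then \eqref{dec} holds, $P\eta=\eta$, and $|z|+\|\eta\|_{H^1}\lesssim\delta$. With $L$ and $\mathbf T$ acting in $y$, equation \eqref{nls} becomes
\begin{equation}\label{req}
(L-\im\partial_\tau)r=N(r)+\mT(\phi+r),
\end{equation}
where
\[
\mathbf m=\Big(1-\frac{\partial_t\vartheta-v\partial_tD/2+v^2/4}\omega,\ -\frac{\partial_tv}{2\omega^{3/2}},\ \frac{v-\partial_tD}{\sqrt\omega},\ \frac{\partial_t\omega}{\omega^2}\Big).
\]
Put $\mathbf n_j=\partial_\tau z_j+\im\lambda_jz_j$. For a bounded interval $I$ of the variable $\tau$, put
\begin{gather*}
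\|\eta\|_{\Sigma_A}=\|\eta'\|_{L^2_{-4/A}}+A^{-1}\|\eta\|_{L^2_{-4/A}}+\|\eta\|_{L^2_{-a/2}},\\
\cX=\|\cD\|_{L^2(I)}+\|\eta\|_{L^2(I,\Sigma_A)} .
\end{gather*}
The theorem rests on four estimates, whose constants do not depend on $I$.

\begin{proposition}\label{modpar}
We have
\begin{gather}
(L-\im\partial_\tau)\eta=f(\eta)+\mT\eta+\Pi R+\mathcal E,\label{eta}\\
|\mathbf m|+|\mathbf n|+\delta^{-c}\|\mathcal E\|_{L^2_a}\lesssim\cD+\|\eta\|_{L^2_{-a}}.\label{mn}
\end{gather}
Moreover, for a function $\mathcal C$ supported in $|y|\le2A$,
\begin{equation}\label{loc}
(L-\im\partial_\tau)(\chi_A\eta)=\chi_A\Pi R+\mathcal C,\qquad\|\mathcal C\|_{L^2}\lesssim A^{-1}(\cD+\|\eta\|_{\Sigma_A}).
\end{equation}
\end{proposition}

\begin{proposition}[FGR Estimate]\label{fgr}
\[
\|\cD\|_{L^2(I)}+\|R\|_{L^2(I,L^2_a)}\lesssim C_A\delta+A^{-1/4}\cX .
\]
\end{proposition}

\begin{proposition}[Virial Inequality]\label{vir}
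\[
\|\eta\|_{L^2(I,\Sigma_A)}\lesssim C_A\delta+\|\cD\|_{L^2(I)}+\|R\|_{L^2(I,L^2_a)}+\|\eta\|_{L^2(I,L^2_{-a})}.
\]
\end{proposition}

\begin{proposition}[Smoothing Inequality]\label{smooth}
\[
\|\eta\|_{L^2(I,L^2_{-a})}\lesssim C_A\delta+\|R\|_{L^2(I,L^2_a)}+A^{-1/2}\cX .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
The last three propositions give $\cX\lesssim C_A\delta+A^{-1/4}\cX$. Fix $A\ge4/a_0$ large. Since $\cX<\infty$, we get $\cX\le C_A\delta$ for every $I$, and therefore
\begin{equation}\label{glob}
\|\cD\|_{L^2(\R)}+\|R\|_{L^2(\R,L^2_a)}+\|\eta\|_{L^2(\R,\Sigma_A)}\le C_A\delta .
\end{equation}
For small $\delta$ this yields \eqref{int} by \eqref{D}, and \eqref{fast} by Lemma \ref{lower}. The functions $|z|^4$ and $\|\eta\|^2_{L^2_{-a_0}}$ are integrable, and their derivatives are bounded by \eqref{eta} and \eqref{mn}. This proves \eqref{lim1}.

In Lemma \ref{core} we introduce functions $M$ and $\tilde v$, whose derivatives are integrable by \eqref{glob}. So they converge. By \eqref{lim1} and \eqref{Mv},
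\[
M-\omega^{\frac2{p-1}-\frac12}\|\phi\|_{L^2}^2\to0,\qquad\tilde v-v\to0 .
\]
This proves \eqref{lim2}.
\end{proof}

\section{Proof of Proposition \ref{modpar}}

Let $\mathcal N=N(r)-Q(r_1)-N(r_2)-f(\eta)$. We first show that
\begin{equation}\label{Nest}
\|\mathcal N\|_{L^2_a}\lesssim\delta^c(\cD+\|\eta\|_{L^2_{-a}}).
\end{equation}
Split $\mathcal N=\mathcal N_1+\dots+\mathcal N_4$, with
\begin{align*}
\mathcal N_1&=f(\phi[z]+\eta)-f(\phi[z])-f(\eta)-Df(\phi)\eta,\\
\mathcal N_2&=N(r_1+r_2+W)-N(r_1+r_2),\\
\mathcal N_3&=N(r_1+r_2)-N(r_1)-N(r_2),\\
\mathcal N_4&=N(r_1)-Q(r_1).
\end{align*}
By \eqref{f1} we have both $|\mathcal N_1|\lesssim\delta^{2\beta}|\eta|$ and $|\mathcal N_1|\lesssim(|\phi[z]|+\phi)^{2\beta}|\eta|\lesssim e^{-2\beta b|y|}|\eta|$. As $\beta b\ge2a$, their geometric mean gives $\|\mathcal N_1\|_{L^2_a}\lesssim\delta^\beta\|\eta\|_{L^2_{-a}}$.

By \eqref{f2}, \eqref{West} and \eqref{D},
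\[
\|\mathcal N_2\|_{L^2_a}\lesssim|z|^{2\beta}\sigma^{p-b}\lesssim\cD^{1+\beta-10a}.
\]
By \eqref{f3}, \eqref{bump} and $|r_1|^2\phi^{p-2}\lesssim|z'|^2e^{-c_1|y|}$,
\[
|\mathcal N_3|\lesssim|z'|\sigma^{\frac p2}e^{-\frac{c_1}2(|y|+||y|-X|)}\lesssim|z'|\sigma^{\frac p2+\frac{c_1}4}e^{-\frac{c_1}4|y|}.
\]
So $\|\mathcal N_3\|_{L^2_a}\lesssim\cD^{1+c}$ by \eqref{D}. Finally, \eqref{f4} with $\varepsilon=c_1/2$ gives $|\mathcal N_4|\lesssim|z'|^{2+\varepsilon}e^{-c_1|y|/2}$. Since $\cD\lesssim\delta$, we obtain \eqref{Nest}.

Applying $1-\Pi$ to \eqref{req} gives
\[
-\im\sum_j[\mathbf n_j\xi_j]-\mT\phi=(1-\Pi)\big(N(r)+\mT r\big).
\]
The left side is an injective real linear function of $(\mathbf m,\mathbf n)$. The operator $1-\Pi$ has finite rank, and it is built from functions that are $O(e^{-\kappa_J|y|})$ together with their derivatives. So \eqref{bump} gives $\|(1-\Pi)N(r_2)\|_{L^2}\lesssim\sigma^{p+c_1/2}\lesssim\cD$. The rest of the right side is $O(\cD+\|\eta\|_{L^2_{-a}}+\delta|\mathbf m|)$ by \eqref{Nest}. This proves the bound on $\mathbf m$ and $\mathbf n$.

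By \eqref{Weq}, $(L-\im\partial_\tau)W=\Pi(N(r_2)-R_2)-\im DW\mathbf n_J$. Applying $\Pi$ to \eqref{req}, we get \eqref{eta} with
\[
\mathcal E=\Pi\big(\mathcal N+\mT(r_1+r_2+W)\big)-(1-\Pi)\big(f(\eta)+\mT\eta\big)+\im DW\mathbf n_J .
\]
The bound on $\mathcal E$ follows from \eqref{Nest}, \eqref{West} and the bound on $\mathbf m,\mathbf n$. Lastly,
\[
\mathcal C=-2\chi_A'\eta'-\chi_A''\eta+\chi_A\big(f(\eta)+\mT\eta+\mathcal E\big).
\]
In $L^2$, the first two terms are $O(A^{-1}\|\eta\|_{\Sigma_A})$ and the third is at most $C_A\delta^c(\cD+\|\eta\|_{\Sigma_A})$. \qed

\section{The Fermi Golden Rule: proof of Proposition \ref{fgr}}

Let $(\mathsf b_l)$ list the functions
\[
z_iz_j,\quad z_i\bar z_j\quad(i,j\in\mathcal S),\qquad\gamma_n(\rho)e^{\im n\theta}\quad(n\ge2),
\]
and their conjugates. Under the linear flow $z_j\mapsto e^{-\im\lambda_j\tau}z_j$, the function $\mathsf b_l$ is multiplied by $e^{-\im\nu_l\tau}$. The frequency $\nu_l$ is one of $\pm(\lambda_i+\lambda_j)$, $\lambda_i-\lambda_j$, $\pm n\lambda_J$. By \eqref{Fn}, \eqref{West}, \eqref{Fn1} and \eqref{D},
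\begin{equation}\label{b}
\|\mathsf b\|_{\ell^2}\sim\cD,\qquad\|\mathsf b\|_{\ell^1}\lesssim\min\{\delta,\cD^{1-10a}\},\qquad\|\nabla_z\mathsf b\|_{\ell^2}\lesssim|z|^{2\beta}\lesssim\cD^\beta .
\end{equation}

\begin{lemma}\label{avg}
For constants $c_{ll'}$ with $|c_{ll'}|\le1$,
\[
\Big|\int_I\sum_{\nu_l\ne\nu_{l'}}c_{ll'}\mathsf b_l\overline{\mathsf b_{l'}}\,d\tau\Big|\lesssim\delta^2+\delta^c\cX^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal K(z)=\im\sum_{\nu_l\ne\nu_{l'}}c_{ll'}(\nu_l-\nu_{l'})^{-1}\mathsf b_l\overline{\mathsf b_{l'}}$. The sums $\sum_{l:\nu_l\ne\nu_{l'}}|\nu_l-\nu_{l'}|^{-2}$ are bounded uniformly in $l'$. So by \eqref{b}, $|\mathcal K|\lesssim\delta^2$ and
\[
|D\mathcal K|\lesssim\|\mathsf b\|_{\ell^1}\|\nabla_z\mathsf b\|_{\ell^2}\lesssim\delta^c\cD .
\]
The integrand equals $\partial_\tau\mathcal K(z)-D\mathcal K(z)\mathbf n$, and \eqref{mn} concludes the proof.
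\end{proof}

We have $R=\sum\mathsf b_lR_l$, with functions $R_l$ bounded in $L^2_a$. Each frequency occurs a bounded number of times. Expanding the square, Lemma \ref{avg} gives
\begin{equation}\label{RD}
\|R\|^2_{L^2(I,L^2_a)}\lesssim\|\cD\|^2_{L^2(I)}+\delta^2+\delta^c\cX^2 .
\end{equation}
It remains to bound $\cD$. Set
\[
G[z]=\sum_{j\in\mathcal S}\big[\Gamma_jz_j^2\,\overline{g^{(j)}}\big]+\sum_{n\ge2}\big[\gamma_ne^{\im n\theta}\,\overline{g_n}\big],\qquad\mathcal J=\langle\im\chi_A\eta,G\rangle .
\]
By \eqref{g}, $\|\chi_{2A}g_n\|_{H^{-1}}\le C_An^{-1/2}$. Hence \eqref{b} and \eqref{Fn1} give
\[
|\mathcal J|\le C_A\delta^2,\qquad\|\chi_{2A}DG\|_{H^{-1}}\le C_A\delta^c .
\]
By \eqref{bracket}, $(L-\im\partial_\tau)G=-\im DG\,\mathbf n$. So \eqref{loc} implies
\begin{equation}\label{Jdot}
\partial_\tau\mathcal J=-\langle\chi_A\Pi R,G\rangle-\langle\mathcal C,G\rangle+\langle\im\chi_A\eta,DG\,\mathbf n\rangle .
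\end{equation}
This is first obtained for the partial sums of $G$, and it passes to the limit after integration in $\tau$.

The integral over $I$ of the last term is at most $C_A\delta^c\cX^2$. As for \eqref{RD},
\[
\int_I\|G\|^2_{L^2(|y|\le2A)}d\tau\lesssim A(\delta^2+\cX^2).
\]
With \eqref{loc}, this gives $\int_I|\langle\mathcal C,G\rangle|\,d\tau\lesssim A^{-1/2}(\delta^2+\cX^2)$.

In $\langle\chi_A\Pi R,G\rangle$, the products of different frequencies are handled by Lemma \ref{avg}. Since $\mathcal S\subset\{1,2\}$, the numbers $\lambda_i+\lambda_j$ with $i\le j$ in $\mathcal S$ are distinct. They exceed $1>|\lambda_i-\lambda_j|$, and they are smaller than $2\lambda_J$ if the mode $J$ is weakly bound. Lemma \ref{res} gives
\[
(\chi_A\Pi Q_j,g^{(j)})=\Gamma_j+O(e^{-aA}),\qquad(\chi_A\Pi h_n,g_n)=1+O(e^{-aA}).
\]
Therefore the products of equal frequencies add up to
\[
\sum_{j\in\mathcal S}|\Gamma_j|^2|z_j|^4+\sum_{n\ge2}|\gamma_n|^2+O(e^{-aA}\cD^2)\gtrsim\cD^2 .
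\]
Integrating \eqref{Jdot}, we find $\|\cD\|^2_{L^2(I)}\lesssim C_A\delta^2+A^{-1/2}\cX^2$. Together with \eqref{RD}, this proves the proposition. \qed

\section{High energies: proof of Proposition \ref{vir}}

Here we use the variables $(t,x)$. Let $u_c$ be the right side of \eqref{frame} with $\eta$ in place of $\phi+r$, and let
\[
\Theta=\cD+\|R\|_{L^2_a}+\|\eta\|_{L^2_{-a}} .
\]
By \eqref{eta}, $\im\partial_tu_c+\partial_x^2u_c+f(u_c)=\mathsf S$, where $\mathsf S$ is the transform under \eqref{frame} of $-\omega(Df(\phi)\eta+\Pi R+\mathcal E)$. By \eqref{mn},
\begin{equation}\label{S}
\int\langle x-D\rangle|\mathsf S|\,(|u_c|+|\partial_xu_c|)\,dx\lesssim\Theta\|\eta\|_{\Sigma_A}.
\end{equation}
With $\mathsf j(u)=\Im(\bar u\partial_xu)$, we have
\begin{gather}
\partial_t|u_c|^2+2\partial_x\mathsf j(u_c)=2\Im(\bar u_c\mathsf S),\label{law1}\\
\partial_t\mathsf j(u_c)+\partial_x\Big(2|\partial_xu_c|^2-\tfrac12\partial_x^2|u_c|^2-\tfrac{p-1}{p+1}|u_c|^{p+1}\Big)=\Re\big(\mathsf S\partial_x\bar u_c-\bar u_c\partial_x\mathsf S\big).\label{law2}
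\end{gather}
These identities hold in the sense of distributions, as one sees by mollifying in $x$. They also hold for $u$, with $\mathsf S=0$.

We do not know that $\partial_tv$ and $\partial_tD-v$ are integrable in time. For this reason we center the virial functional at the center of mass of $|u|^2-|u_c|^2$.

\begin{lemma}\label{core}
Let $M=\int(|u|^2-|u_c|^2)$ and
\[
\tilde v=\frac2M\int\big(\mathsf j(u)-\mathsf j(u_c)\big),\qquad\widetilde D=\frac1M\int x\big(|u|^2-|u_c|^2\big).
\]
Then $M\sim1$, $|\tilde v-v|+|\widetilde D-D|\lesssim\delta$, and
\[
|\partial_tM|+|\partial_t\tilde v|+|\partial_t\widetilde D-\tilde v|\lesssim\Theta\|\eta\|_{\Sigma_A}.
\]
\end{lemma}

\begin{proof}
The integrals converge because $\phi[z]\in H^1_b$. From \eqref{dec},
\begin{equation}\label{Mv}
\begin{aligned}
M&=\omega^{\frac2{p-1}-\frac12}\langle\phi[z],\phi[z]+2\eta\rangle,\\
\tilde v-v&=\frac2M\,\omega^{\frac2{p-1}}\Im\int\overline{(\phi[z]+2\eta)}\,\partial_y\phi[z]\,dy,
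\end{aligned}
\end{equation}
and there is a similar formula for $\widetilde D-D$. This gives the first bounds. By \eqref{law1} and \eqref{law2},
\begin{gather*}
\partial_tM=-2\Im\int\bar u_c\mathsf S,\qquad\partial_t(M\tilde v)=-4\Re\int\mathsf S\partial_x\bar u_c,\\
\partial_t\widetilde D-\tilde v=-\frac2M\Im\int(x-\widetilde D)\bar u_c\mathsf S .
\end{gather*}
Now apply \eqref{S}.
\end{proof}

We take the weights of \cite{KMM},
\[
\zeta_A(x)=\exp\Big(-\frac{|x|}A(1-\chi(x))\Big),\qquad\varphi_A(x)=\int_0^x\zeta_A^2,
\]
and evaluate them at $x-\widetilde D$. Set
\[
\mathcal I=\int\varphi_A\Big(\mathsf j(u_c)-\frac{\tilde v}2|u_c|^2\Big)dx,\qquad\mathsf g=\zeta_Ae^{-\frac\im2\tilde vx}u_c .
\]
Then $|\mathcal I|\lesssim A\delta^2$. We differentiate $\mathcal I$ using \eqref{law1} and \eqref{law2}. The terms containing $\mathsf S$ are bounded by \eqref{S}, since $|\varphi_A(x)|\le|x|$. The terms containing $\partial_t\tilde v$ or $\partial_t\widetilde D-\tilde v$ carry a factor $O(A\delta^2)$ and are bounded by Lemma \ref{core}. After an integration by parts we find
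\[
\partial_t\mathcal I=2\|\mathsf g'\|_{L^2}^2+\int(\log\zeta_A)''|\mathsf g|^2-\frac{p-1}{p+1}\int\zeta_A^2|u_c|^{p+1}+O(\Theta\|\eta\|_{\Sigma_A}).
\]
The second term is $O(\Theta^2)$, because $(\log\zeta_A)''$ is bounded and supported in $[-2,2]$.

For the third term we use the argument of \cite{KMM}. The integral is comparable to $\mathcal B=\int e^{2\beta|x-\widetilde D|/A}|\mathsf g|^{p+1}$. Integration by parts and Cauchy--Schwarz give
\[
\mathcal B\lesssim A\int e^{2\beta|x-\widetilde D|/A}|\mathsf g|^p|\mathsf g'|\lesssim A\|u_c\|_{L^\infty}^\beta\mathcal B^{1/2}\|\mathsf g'\|_{L^2}.
\]
So $\mathcal B\lesssim A^2\delta^{2\beta}\|\mathsf g'\|_{L^2}^2$, and for small $\delta$
\begin{equation}\label{virfin}
\|\mathsf g'\|_{L^2}^2\le\partial_t\mathcal I+C\Theta^2+C\Theta\|\eta\|_{\Sigma_A}.
\end{equation}

Finally, $|\mathsf g|\lesssim\langle y\rangle^{1/2}(\|\mathsf g'\|_{L^2}+\Theta)$. Since $|v-\tilde v|\le1/A$, we also have
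\[
|\eta|\lesssim e^{2|y|/A}|\mathsf g|,\qquad|\eta'|\lesssim e^{2|y|/A}\big(|\mathsf g'|+A^{-1}|\mathsf g|\big).
\]
Hence $\|\eta\|_{\Sigma_A}\lesssim\|\mathsf g'\|_{L^2}+\Theta$. Integrating \eqref{virfin} proves the proposition. \qed

\section{Low energies: proof of Proposition \ref{smooth}}\label{sec:low}

Let $Y\in H^2$ have compact support, and let $F,Z$ be as in part 1 of Lemma \ref{res}. Then $(PY,F)=(Y,\bL_EZ)=(\bL_EY,Z)$. By duality,
\begin{equation}\label{lap}
\|PY\|_{L^2_{-a}}\lesssim\|\bL_EY\|_{L^1}\qquad\text{uniformly in }E\in\R .
\end{equation}
Choose a smooth $\varsigma(\tau)$ equal to $1$ on $I$, supported within distance $1$ of $I$, with $|\varsigma|+|\varsigma'|\lesssim1$. Set
\[
Y=\varsigma\chi_A(\eta,\bar\eta)^\intercal,\qquad\mathcal F=(\bL_0-\im\sigma_3\partial_\tau)Y .
\]
By \eqref{loc}, on $I$ the components of $\mathcal F$ are $\chi_A\Pi R+\mathcal C$ and its conjugate. Outside $I$ we have $\|\mathcal F(\tau)\|_{L^2}\le C_A\delta$. Cauchy--Schwarz in $y$ gives
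\[
\|\mathcal F\|_{L^1_yL^2_\tau}\lesssim C_A\delta+\|R\|_{L^2(I,L^2_a)}+A^{-1/2}\cX .
\]
The Fourier transforms in $\tau$ satisfy $\bL_E\widehat Y(E)=\widehat{\mathcal F}(E)$. By \eqref{lap}, Minkowski's inequality and Plancherel's theorem,
\[
\|PY\|_{L^2_\tau L^2_{-a}}\lesssim\|\widehat{\mathcal F}\|_{L^2_EL^1_y}\le\|\widehat{\mathcal F}\|_{L^1_yL^2_E}\sim\|\mathcal F\|_{L^1_yL^2_\tau}.
\]
To conclude, write $\eta=P\chi_A\eta+P(1-\chi_A)\eta$. The last term is $O(e^{-aA/2}\|\eta\|_{\Sigma_A})$ in $L^2_{-a}$. \qed

\section{Proof of Proposition \ref{generic}}

Let $I_1=(1,2]$ and $I_2=(1,p_2)$. Since $\lambda_j$ is simple, $\lambda_j$ and $\xi_j$ extend holomorphically to a complex neighborhood of each $p\in I_j$. By \eqref{LS}, the bounds of Lemma \ref{tail} are locally uniform in $p$, also for complex $p$.

By Proposition \ref{modes}, $d_2>0$ near $1$ and $d_2<0$ near $p_2$. So $\{p\in[p_4,p_2):d_2\ge0\}$ is a compact subset of $I_2$, and it contains only finitely many zeros of $d_2$. Recall that $d_1>0$, and that $d_3<0$ for $p\ge p_4$. It remains to show that $\Gamma_1$ and $\Gamma_2$ have finitely many zeros in $[p_4,2]$. We fix $j\in\{1,2\}$ and omit it from $\lambda,\kappa,d,\xi$.

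\medskip
\emph{Step 1: continuation of the condition $\Gamma_j=0$ to all of $I_j$.}
By Lemma \ref{fred}, the even solutions of $\bL_{2\lambda}g=0$ in $L^2_{-b}$ form a line, which is the same for all $b\in(\Re\sqrt{1-2\lambda},1)$. If $2\lambda>1$, this line is spanned by $g^{(j)}$. A generator $g$ can be chosen locally analytic in $p$. Indeed, for a suitable fixed $h$ the analytic family $(Y,\gamma)\mapsto\bL_{2\lambda}Y+\gamma h$ is invertible, and the second component of its inverse has the form $F\mapsto(F,g)$.

If $2\lambda\le1$, then $\sqrt{1-2\lambda}=\sqrt{2\kappa^2-1}<2\kappa-1=d-2\beta$. So $(Q_j,g)$ is defined and analytic wherever $d>0$. This covers $I_1$, and the part $p\le5/3$ of $I_2$.

For $j=2$ and $p>3/2$, Lemma \ref{tail} gives $Q_2=\phi^d(\mathbf c+O(\phi^{2\beta}))$, with $\mathbf c=\beta(\mathsf q(1,0),\mathsf q(0,1))^\intercal$. The matrix $1-d^2-2\lambda\sigma_3$ is invertible, since $|d|\le1<2\lambda$. Put
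\[
\widetilde Q_2=Q_2-\bL_{2\lambda}\big(\phi^d(1-d^2-2\lambda\sigma_3)^{-1}\mathbf c\big)=O(\phi^{d+2\beta}).
\]
As $d+2\beta=2\kappa+2p-3>0$, the function $(\widetilde Q_2,g)$ is analytic on $(3/2,p_2)$. It equals $(Q_2,g)$ where $d>0$.

So the zeros of $\Gamma_j$ lie in a subset of $I_j$ that is locally the zero set of an analytic function. If this set has no accumulation point in $I_j$, we are done. Otherwise it is all of $I_j$. Then, by Lemma \ref{fred}, for every small $\beta$ there is a real $Y$ with
\begin{equation}\label{contra}
\bL_{2\lambda}Y=Q_j,\qquad Y\in H^2_{d-\beta/2}.
\end{equation}
We show that this is impossible.

\medskip
\emph{Step 2: a compactness lemma.}
From now on $y=\beta x$. We have $\bL_E(\phi w)=-\beta\phi\,\mathcal M_{E/\beta}w$, where
\[
\mathcal M_\ell=\beta\partial_y^2-2\tanh y\,\partial_y+\ell\sigma_3+(1+\beta)\sech^2y\,K .
\]
Let $\mathcal M^0_\ell$ be this operator at $\beta=0$.

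\begin{lemma}\label{comp}
Let $\beta\to0$ and $\ell\to\ell_0$ along a sequence, and let $\nu\in\R$ with $2\nu\ne\pm\ell_0$. Let $\mathcal M_\ell w=F$, where for each $\beta$ the real function $w$ and all its derivatives are $O(e^{\nu|y|})$. Assume that, uniformly in $\beta$,
\[
\|w\|_{L^2(-1,1)}\le C,\qquad|F|\le Ce^{\nu|y|},\qquad|F^{(n)}|\le C_ne^{C|y|}\ \text{ for all }n .
\]
Then, uniformly for small $\beta$, $|w|\le C'e^{\nu|y|}$ and $|w^{(n)}|\le C_n'e^{C'|y|}$ for all $n$.
\end{lemma}

\begin{proof}
For a large integer $m$ let $\|w\|_n=\sum_{i\le n}\|\sech^my\;w^{(i)}\|_{L^2}$. Differentiate the equation $n$ times and integrate against $-\sech^{2m}y\;w^{(n)}$. If $\beta m^2\le1$, we get
\begin{multline*}
\int\big(2m\tanh^2y+2n\sech^2y-C_0\big)|w^{(n)}|^2\sech^{2m}y\,dy\\
\le\big(\|F\|_n+C_n\|w\|_{n-1}\big)\|w\|_n,
\end{multline*}
where $C_0$ does not depend on $m,n,\beta$, and $\|w\|_{-1}=0$. Fix $m$ large. The case $n=0$ bounds $\|w\|_0$. For $n\ge m$ the bracket on the left is at least $2m-C_0$, and interpolation bounds $\|w\|_n$. This gives the estimates on $w^{(n)}$.

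For $y\ge y_0$, each component solves
\[
\beta w_i''-2w_i'\pm\ell w_i=\widetilde F_i,\qquad\widetilde F=F+O\big(e^{-2y}(|w|+|w'|)\big).
\]
The characteristic roots are $\nu_-=\pm\ell/2+O(\beta)$ and $\nu_+=2/\beta+O(1)$. By the growth assumption,
\[
w_i'-\nu_-w_i=-\beta^{-1}\int_y^\infty e^{\nu_+(y-y')}\widetilde F_i(y')\,dy' .
\]
Integrate this from $y_0$ if $\nu>\nu_-$, and from $+\infty$ if $\nu<\nu_-$. We obtain
\[
\sup_{y\ge y_0}e^{-\nu y}(|w|+|w'|)\le C\Big(e^{-\nu y_0}|w(y_0)|+\sup_{y\ge y_0}e^{-\nu y}|\widetilde F|\Big),
\]
with $C$ independent of $\beta$ and $y_0$. For a large fixed $y_0$, the term $\widetilde F-F$ is absorbed. The half line $y\le-y_0$ is treated in the same way.
\end{proof}

We also need a property of the limit equation. Let $w\ne0$ be smooth with $\mathcal M^0_\ell w=0$, where $\ell>0$. Since $|w'|\lesssim|w|/|y|$ near $0$, the function $w$ vanishes at $0$ to a finite order $n\ge0$. Its leading Taylor coefficient is an eigenvector of $\ell\sigma_3+K$ with eigenvalue $2n$. Hence
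\begin{equation}\label{ind}
1+\ell^2=(2n-1)^2,
\end{equation}
and this coefficient is a multiple of $(1,\sqrt{1+\ell^2}-\ell)^\intercal$.

\medskip
\emph{Step 3: the limit $p\to1$.}
Let $\ell=\lambda/\beta$. By Proposition \ref{modes}, along a sequence $\beta\to0$ we have $\ell\to\ell_0\in[2j,2j+1]$ and $(1-\kappa)/\beta\to\ell_0/2$. Let $w=\xi/\phi$, now normalized by $\|w\|_{L^2(-1,1)}=1$. Lemma \ref{comp} applies with $F=0$ and $\nu=(\ell_0+1)/2$. So a subsequence converges in $C^\infty_{\rm loc}$ to some $w^0\ne0$ with $\mathcal M^0_{\ell_0}w^0=0$. By \eqref{ind}, $\ell_0^2=8$ if $j=1$ and $\ell_0^2=24$ if $j=2$.

Up to a sign, both components of $w^0$ are positive for small $y>0$. They stay positive, because the system $2\tanh y\,w'=(\ell_0\sigma_3+\sech^2y\,K)w$ has positive off-diagonal entries. Hence $(w^0_1)'\ge\frac{\ell_0}2w_1^0$, and
\begin{equation}\label{grow}
w_1^0(y)\gtrsim e^{\ell_0y/2}\qquad\text{for }y\ge1 .
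\end{equation}

Now let $U=Y/\phi$, with $Y$ as in \eqref{contra}. Then
\[
\mathcal M_{2\ell}U=-(1+\beta)\sech^2y\,\big(\mathsf q(w_1,w_2),\mathsf q(w_2,w_1)\big)^\intercal .
\]
The right side is $O(e^{(\ell_0-1)|y|})$ uniformly in $\beta$. Also $(1-d+\beta/2)/\beta\to\ell_0-\frac32$. So for each small $\beta$, the function $U$ and its derivatives are $O(e^{(\ell_0-1)|y|})$. We may therefore use Lemma \ref{comp} with $2\ell$ and $\nu=\ell_0-1$.

The number $1+4\ell_0^2$ is $33$ or $97$, so it is not a square. By \eqref{ind}, the equation $\mathcal M^0_{2\ell_0}U=0$ has no nonzero smooth solution. It follows that $\|U\|_{L^2(-1,1)}$ stays bounded, since otherwise a subsequence of $U/\|U\|_{L^2(-1,1)}$ would converge to such a solution. Thus a subsequence of $U$ converges to a smooth $U^0=O(e^{(\ell_0-1)|y|})$, which solves
\[
\mathcal M^0_{2\ell_0}U^0=-\sech^2y\begin{pmatrix}\frac12(w_1^0)^2+w_1^0w_2^0-\frac12(w_2^0)^2\\[2pt] \frac12(w_2^0)^2+w_1^0w_2^0-\frac12(w_1^0)^2\end{pmatrix}.
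\]
Using $\mathcal M^0_{\ell_0}w^0=0$, one checks that $\frac12\big((w_1^0)^2,(w_2^0)^2\big)^\intercal$ solves the same equation. By uniqueness it equals $U^0$. So $(w_1^0)^2=O(e^{(\ell_0-1)y})$, which contradicts \eqref{grow}. \qed

\end{document}
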